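\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\mS}{\mathbb S}
\newcommand{\mA}{\mathcal A}
\newcommand{\mB}{\mathcal B}
\newcommand{\mG}{\mathcal G}
\newcommand{\mI}{\mathcal I}
\newcommand{\mJ}{\mathcal J}
\newcommand{\mM}{\mathcal M}
\newcommand{\mN}{\mathcal N}
\newcommand{\mO}{\mathcal O}
\newcommand{\mR}{\mathcal R}
\newcommand{\mW}{\mathcal W}
\newcommand{\fF}{\mathfrak F}
\newcommand{\na}{\nabla}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\pc}{\preccurlyeq}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Av}{Av}

\title{Derivation of a corrected Doi--Saintillan--Shelley model\\ from the dynamics of rigid micro-swimmers}
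\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study $N$ rigid swimmers in a three-dimensional Stokes fluid, with exact many-body hydrodynamic interactions, hard-core exclusion, and independent translational and rotational noises. The volume fraction vanishes like a power of $N$, while the active stress is of order one. We prove that the swimmers and the fluid converge, on every bounded time interval and with an algebraic rate, to the solution of a closed kinetic system. This system is the Doi--Saintillan--Shelley model with an additional local alignment term, of the same order as the other terms and determined by the two-swimmer problem. The new term vanishes for spherical bodies, for which the classical model is thus justified. For elongated bodies we compute its principal part and show that the classical model can fail at leading order.
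\end{abstract}

\noindent\textbf{MSC.} 35Q35, 76T20, 76D07, 60K35.

\section{Introduction}

The collective motion of swimming micro-organisms is commonly described by the kinetic model of Saintillan and Shelley \cite{SS}, which adapts Doi's theory of rods \cite{DE}. In this \emph{DSS model}, a Fokker--Planck equation for positions and orientations is coupled to a Stokes equation forced by an \emph{active stress}. A basic question is whether it follows from the motion of the individual swimmers. The difficulty is that a swimmer is turned by the velocity gradient, and the gradient created by a neighbour at distance $r$ behaves like $r^{-3}$. Close neighbours therefore matter as much as the far field. The following is known.

\begin{itemize}
\item For a \emph{prescribed} dilute configuration of spherical swimmers, Girodroux-Lavigne \cite{GL} derived the Stokes equation with active stress, and discussed its coupling to a Fokker--Planck equation formally. Bernou, Duerinckx and Gloria \cite{BDG} treated a non-dilute steady model. H\"ofer, Leocata and Mecherbet \cite{HLM} derived Doi's elastic stress in a model where the fluid does not act back on the particles.

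\item Duerinckx \cite{Due} studied the \emph{dynamics} of well-separated, non-Brownian, weakly active particles. There the particles perturb the fluid by an amount of the order of the volume fraction $\lambda$. Their effect on each other's orientations and their swimming speed lie within the error terms. The mean-field description of Brownian suspensions with spatial diffusion is stated there as an open problem.

\item H\"ofer, Mecherbet and Schubert \cite{HMS} showed that, without noise, no mean-field model describes the orientations to order $\lambda$ for all configurations. For passive non-Brownian particles with stationary random data, G\'erard-Varet and H\"ofer \cite{GVH} identified the missing term. It is of order $\lambda$ and depends on the initial two-point correlation. This is the closest result to ours.

\item Without fluid, continuum models for active hard spheres are derived formally in \cite{BBES}, and a lattice model is treated rigorously in \cite{Eri}. In physics, alignment through short-range hydrodynamics has been studied with approximate closures, see for instance \cite{Hoe}.
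\end{itemize}

To our knowledge, no kinetic model has been derived from rigid swimmers when the flow they create turns them at a rate of order one. This is the regime of the instabilities found in \cite{SS}, and the one treated here.

\subsection{Model and assumptions}

The reference swimmer consists of a body $K$ and a force $\fF$, both supported in the open unit ball and invariant under the orthogonal maps that fix $e_3$. The body is the closure of a smooth connected open set with connected exterior. The force is a bounded density plus finitely many point forces outside $K$, and has zero resultant. After a change of units, this includes the ball with a point force of \cite{GL}. We write $K^p,\fF^p$ for their images under a rotation sending $e_3$ to $p\in\mS^2$.

Swimmer $i$ has size $a$, centre $x_i$, orientation $p_i$, and
\[
K_i:=x_i+aK^{p_i},\qquad \fF_i:=\frac1{Na^4}\,\fF^{p_i}\Big(\frac{\cdot-x_i}a\Big).
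\]
Its force dipole is thus of order $1/N$. We fix $R>2$, set $b:=Ra$ and $x_{ij}:=x_i-x_j$, and impose the hard-core condition $|x_{ij}|\ge b$. Given $g\in C_c^\infty(\R^3)^3$, the fluid velocity solves
\begin{equation}\label{stokes}
\left\{\begin{aligned}
-\Delta u_N+\na P_N&=g+\textstyle\sum_i\fF_i,\quad \dv u_N=0&&\text{in }\R^3\setminus\cup_iK_i,\\
u_N(x)&=V_i+\Omega_i(x-x_i)&&\text{in }K_i,
\end{aligned}\right.
\end{equation}
where the vectors $V_i$ and the skew matrices $\Omega_i$ are fixed by the balance of forces and torques. Precisely, let $G$ be the Oseen tensor and $H$ the space of divergence-free fields in $\dot H^1\cap L^6(\R^3)$, with scalar product $(u,v)_H=2\int D(u):D(v)$. Then $u_N$ is the unique field that is rigid on each $K_i$ and differs from $G\star(g+\sum\fF_i)$ by an element of $H$ orthogonal to all fields of $H$ that are rigid on each $K_i$.

The swimmers move according to
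\begin{equation}\label{sde}
\left\{\begin{aligned}
\mathrm dx_i&=V_i\dd t+\sqrt{2D_0}\dd \beta_i+\sum_{j\ne i}\frac{x_{ij}}b\dd L_{ij},\\
\mathrm dp_i&=\omega_i\dd t+\sqrt{2D_r}\,(Id-p_i\otimes p_i)\circ\mathrm d\beta_i',\qquad \omega_i:=\Omega_ip_i.
\end{aligned}\right.
\end{equation}
Here $D_0,D_r>0$, the $\beta_i,\beta_i'$ are independent Brownian motions in $\R^3$, and the local time $L_{ij}=L_{ji}$ increases only when $|x_{ij}|=b$. Without drift, this system has a unique strong solution \cite{ST}. For fixed $N$ the drift is bounded (Proposition \ref{prop:vel}), so by Girsanov's theorem \eqref{sde} has a global solution, unique in law.

\medskip\noindent\textbf{Assumptions.} Let $\lambda:=Na^3$ and $f_N(t):=\frac1N\sum_i\delta_{(x_i(t),p_i(t))}$, and let $d_{BL}$ be the bounded Lipschitz distance. For some $c,C,\gamma>0$ we assume
\begin{equation}\tag{H0}\label{H0}
Na^2\ge c,\qquad \lambda\le N^{-\gamma}.
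\end{equation}
The initial configuration is deterministic, lies in a fixed compact set, and satisfies
\begin{gather}
d_{BL}(f_N(0),f^0)\le CN^{-\gamma},\tag{H1}\label{H1}\\
\min_{i\ne j}|x_{ij}|\ge2b,\qquad \sup_x\sharp\{i:\ |x_i-x|\le N^{-1/3}\}\le C\log N,\tag{H2}\label{H2}
\end{gather}
where $f^0$ is a Lipschitz probability density with compact support. The usual condition $|x_{ij}|\ge cN^{-1/3}$ implies \eqref{H2} for large $N$. Nothing is assumed at positive times.

\medskip\noindent\textbf{Aim of the study.} We look for a closed equation for the limit of $f_N$. Its coefficients come from three elementary problems for swimmers of unit size.
\begin{itemize}
\item One swimmer $(K^p,\fF^p)$ creates a flow $v[p]$, equal by symmetry to $U_*p$ on $K^p$. It is free of force and torque, so $\na^k(v[p]-v_\infty[p])=O(|y|^{-3-k})$ for $|y|\ge1$, where
\[
v_\infty[p](y):=-\frac3{8\pi}\frac{\sigma(p):y\otimes y}{|y|^5}\,y,\qquad \sigma(p):=\alpha\Big(p\otimes p-\frac13Id\Big).
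\]
Pushers have $\alpha<0$ and pullers have $\alpha>0$.
\item A passive body $K^p$ in the linear flow $y\mapsto Ey$ turns at the rate $J(p)E:=(Id-p\otimes p)(\xi E^{sym}+E^{skew})p$, where $\xi$ depends only on $K$ \cite{Bre}.
\item For two swimmers in an otherwise quiescent fluid, located at $(y,p)$ and $(0,q)$ with $|y|>2$, we denote by $W(y,p,q)$ the rate of change of $p$.
\end{itemize}
The swimming speed is $U_N:=U_*/(Na^2)$. It is bounded, and we assume that $U_N\to U_0$. The case where $Na^2$ is constant is the scaling of \cite{SS}. We define
\begin{equation}\label{defA}
\mA(p,q):=\frac{\alpha\xi}5(p\cdot q)\big(q-(p\cdot q)p\big)+\lim_{r\to\infty}\int_{R<|y|<r}W(y,p,q)\dd y.
\end{equation}
The limit exists and $\mA$ is smooth (Lemma \ref{lem:W}). The effective system is
\begin{equation}\label{limit}
\left\{\begin{aligned}
&\partial_tf+\dv_x\big((U_0p+u)f\big)+\dv_p(\omega f)=D_0\Delta_xf+D_r\Delta_pf,\qquad f(0)=f^0,\\
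&-\Delta u+\na P=g+\dv\sigma_1,\quad\dv u=0,\qquad\sigma_1:=\int_{\mS^2}\sigma(q)f(x,q)\dd q,\\
&\omega(x,p)=J(p)\na u(x)+\int_{\mS^2}\mA(p,q)f(x,q)\dd q.
\end{aligned}\right.
\end{equation}
We write $u[f]$ and $\omega[f]$ for the fields given by the last two lines, with $u$ decaying at infinity. \emph{The DSS model is \eqref{limit} with $\mA$ replaced by zero.} Both systems have a unique global solution (Proposition \ref{prop:pde}).

\medskip\noindent\textbf{Main results.} The swimmers do not stay separated. The first theorem provides a substitute.

\begin{theorem}\label{thm:density}
Assume \eqref{H0} and \eqref{H2}. For all $T,\delta,k>0$ there is $C$ such that
\[
\PP\Big(\sup_{t\le T}\sup_{x\in\R^3}\sharp\{i:\ |x_i(t)-x|\le N^{-1/3}\}>N^\delta\Big)\le CN^{-k}.
\]
\end{theorem}

\begin{theorem}\label{thm:main}
Assume \eqref{H0}, \eqref{H1} and \eqref{H2}, and let $(f,u)$ solve \eqref{limit}. There is $\nu>0$, depending only on $\gamma$, such that for every $T>0$ and every compact $\mathcal K\subset\R^3$,
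\[
\sup_{t\le T}\E\,d_{BL}\big(f_N(t),f(t)\big)+\E\int_0^T\|u_N-u\|_{L^1(\mathcal K)}\dd t\le C\Big(\frac1N+|U_N-U_0|\Big)^\nu,
\]
with $C$ independent of $N$.
\end{theorem}

There is no smallness condition on the time, the data or the activity.

\begin{theorem}\label{thm:DSS}
\begin{enumerate}
\item[(i)] If $K$ is a ball centred at the origin, then $\mA=0$ for every $R>2$, and the limit is the DSS model.
\item[(ii)] For every swimmer, $\mA(p,q)=\frac{\alpha\xi}5(p\cdot q)(q-(p\cdot q)p)+O(R^{-3})$ as $R\to\infty$. If $\alpha\xi\neq0$ and $R$ is large enough, there are data $f^0$ for which the limit in Theorem \ref{thm:main} is not the solution of the DSS model.
\end{enumerate}
\end{theorem}

\noindent\textbf{Paper organization.} Section \ref{sec:split} estimates the Stokes flow in the presence of clusters. Section \ref{sec:density} proves Theorem \ref{thm:density}. Section \ref{sec:local} shows that the relative position of two close swimmers is nearly uniform, which determines the effect of the singular interaction. Theorem \ref{thm:main} is proved in Section \ref{sec:main}. Section \ref{sec:comments} proves Theorem \ref{thm:DSS} and discusses the new term. The two-swimmer problem and the limit system are treated in the appendices.

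\section{Splitting of the solution $u_N$}\label{sec:split}

Throughout, $\delta>0$ is small in terms of $\gamma$, and $N$ is large. We define $M,n,\ell$ by
\[
M:=N^\delta,\qquad n:=M^8,\qquad N\ell^3=M^7.
\]
We write $A\lesssim B$ if $A\le CB$ with $C$ independent of $N$. We write $A\pc B$ if $A\lesssim N^{C_0\delta}B$ with a numerical constant $C_0$. The second notation absorbs fixed powers of $n$ and $\log N$, which are beaten by a fixed power of $\lambda$ when $\delta$ is small. By \eqref{H0},
\begin{equation}\label{scales}
N^{-1}\lesssim a^2\lesssim\lambda^2,\qquad (a/\ell)^3\le\lambda\pc(a/\ell)^3.
\end{equation}
We fix a smooth radial probability density $\eta$ supported in the unit ball and set $\eta_r:=r^{-3}\eta(\cdot/r)$.

Let $\mG$ be the set of $X=(x_i)$ having at most $n$ centres in every closed ball of radius $\ell$. On $\mG$, a ball of radius $r\ge\ell$ contains $O(MNr^3)$ centres, so
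\begin{equation}\label{sums}
\frac1N\sum_j(\ell+|x-x_j|)^{-s}\lesssim M\quad(0<s<3),\qquad \frac1N\sum_j(\ell+|x-x_j|)^{-3}\lesssim M\log N.
\end{equation}
Let $d_i\le d_i'$ be the distances from $x_i$ to its two nearest neighbours, both truncated at $\ell$. Let $t_{ij}:=(a/|x_{ij}|)^3$ and $t_{ii}:=0$. The hard core gives $\sum_jt_{ij}\lesssim\log N$ and $\sum_jt_{ij}^2\lesssim1$. On $\mG$, separating the centres within distance $\ell$ from the others gives
\begin{equation}\label{tsums}
\sum_jt_{ij}\pc(a/d_i)^3,\qquad\sum_{j\ne k}t_{ij}t_{ik}\pc(a/d_i)^3(a/d_i')^3.
\end{equation}

\subsection{The reflected fields}

We use the Hilbert space form of the method of reflections, see \cite{Hof}. Reflections need not converge inside a cluster, so there we rely on an energy estimate.

Let $B_i:=B(x_i,a)$ and $B_i^+:=B(x_i,b/2)$. The $B_i^+$ are disjoint. Let $\mN_i\subset H$ be the orthogonal complement of the fields rigid on $K_i$, and set
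\[
m(\psi):=a^{-3/2}\|\psi\|_H,\qquad|w|_i:=\|\na w\|_{L^\infty(B_i)}+a\|\na^2w\|_{L^\infty(B_i)}.
\]
A \emph{cluster} is a connected component for the relation $|x_{ij}|\le na$. On $\mG$, since $n^2a\le\ell$, a cluster has at most $n$ elements and diameter at most $\ell$.

\begin{lemma}\label{lem:refl}
Let $I\subset\{1,\dots,N\}$, and let $w_i$ be divergence-free on $B_i$ for $i\in I$.
\begin{enumerate}
\item[(i)] There are unique $\psi_i\in\mN_i$ such that, with $S_Iw:=\sum_{i\in I}\psi_i$, the field $w_i+S_Iw$ is rigid on $K_i$ for each $i\in I$. Moreover $m(S_Iw)^2+\sum m(\psi_i)^2\lesssim\sum\|\na w_i\|^2_{L^\infty(B_i)}$.
\item[(ii)] If $\psi\in\mN_j$, then $|\na^k\psi(x)|\lesssim m(\psi)a^3|x-x_j|^{-2-k}$ outside $B_j^+$, and $\|\psi\|_{L^1(B_j^+)}\lesssim m(\psi)a^4$. In particular $|\psi|_i\lesssim m(\psi)t_{ij}$ for $i\ne j$.
\item[(iii)] If $X\in\mG$ and $I=\{1,\dots,N\}$, then $\sum_im(\psi_i)\pc\sum_i|w_i|_i$, and $\sum_{i\in\mathcal C}m(\psi_i)\lesssim\sharp\mathcal C\,\max_j|w_j|_j$ for every cluster $\mathcal C$.
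\end{enumerate}
\end{lemma}

\begin{proof}
(i) Korn's inequality and the Bogovskii operator give $E_iw_i\in H$, supported in $B_i^+$, equal to $w_i$ on $B_i$ up to a rigid motion, with $\|E_iw_i\|_H\lesssim\|D(w_i)\|_{L^2(B_i)}$. For any $\psi_i\in\mN_i$ we have $(\psi_j,E_i\psi_i)_H=\delta_{ij}\|\psi_i\|_H^2$. Hence
\[
\sum\|\psi_i\|_H^2=\Big(\sum\psi_i,\sum E_i\psi_i\Big)_H\lesssim\Big\|\sum\psi_i\Big\|_H\Big(\sum\|\psi_i\|_H^2\Big)^{1/2}.
\]
So the sum of the $\mN_i$ is direct and closed, and is the orthogonal complement of the fields rigid on all $K_i$, $i\in I$. The field $S_Iw$ is the projection of $-\sum E_iw_i$ on this sum.

(ii) For a test field $\varphi$ supported outside $\overline{B_j}$ we have $\int\psi\cdot\varphi=(\psi,G\star\varphi)_H=(\psi,E_j(G\star\varphi))_H$. The pointwise bound follows from the decay of the derivatives of $G$. The $L^1$ bound follows from $H\subset L^6$.

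(iii) Let $m_i:=m(\psi_i)$. For $i\in\mathcal C$, \eqref{sums} gives $\sum_{k\notin\mathcal C}t_{ik}\le n\cdot n^{-3}+C\lambda M\log N\le2n^{-2}$. Applying (i) in $\mathcal C$ to the data $w_i+\sum_{k\notin\mathcal C}\psi_k$, we get
\[
\Big(\sum_{i\in\mathcal C}m_i^2\Big)^{1/2}\lesssim\Big(\sum_{i\in\mathcal C}\Big(|w_i|_i+\sum_{k\notin\mathcal C}t_{ik}m_k\Big)^2\Big)^{1/2}.
\]
Summing over the clusters gives $\sum m_i\lesssim\sqrt n\sum|w_i|_i+n^{-3/2}\sum m_i$, whence the first bound. The same inequality gives $\sum_{\mathcal C}m_i\lesssim\sharp\mathcal C\,(\max|w_j|_j+n^{-2}\max m_j)$. Thus $\max m_j\lesssim n\max|w_j|_j$, and the second bound follows.
\end{proof}

We write $S$ when $I=\{1,\dots,N\}$ and $S_i$ when $I=\{i\}$. On $K_i$ we have $w+S_iw=V+\Omega(x-x_i)$, and we set $\mR_iw:=\Omega p_i$. By Lemma \ref{lem:refl} and a Taylor expansion,
\begin{equation}\label{faxen}
|V-w(x_i)|\lesssim a|w|_i,\quad|\mR_iw|\lesssim\|\na w\|_{L^\infty(B_i)},\quad|\mR_iw-J(p_i)\na w(x_i)|\lesssim a\|\na^2w\|_{L^\infty(B_i)}.
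\end{equation}
The next lemma is proved in Appendix \ref{app:W}.

\begin{lemma}\label{lem:W}
For $|y|\ge R$ we have $W=W^\flat+W^\sharp$, where $W^\flat=J(p)\na v_\infty[q](y)+O(|y|^{-4})$ has zero mean on each sphere $|y|=r$, and $W^\sharp$ and all its derivatives in $(p,q)$ are $O(|y|^{-6})$. Neither $W^\flat$ nor $W^\sharp$ depends on $R$.
\end{lemma}

\subsection{Results on the velocities}

Let $u_g:=G\star g$ and $v_j:=(Na^2)^{-1}v[p_j]((\cdot-x_j)/a)$, so that $|v_j|_i\lesssim\lambda^{-1}t_{ij}$ for $i\neq j$. We split
\[
u_N=u_g+\sum_j\phi_j,\qquad\phi_j:=v_j+\psi_j,
\]
where $\sum\psi_j=Sw$ with $w_i:=u_g+\sum_{j\ne i}v_j$. Note that $|w_i|_i\lesssim\lambda^{-1}\log N$. The field seen by swimmer $i$ is $w^i:=u_N-\phi_i$. We have
\begin{equation}\label{single}
\psi_i=S_iw^i,\qquad\omega_i=\mR_iw^i,\qquad V_i=U_Np_i+w^i(x_i)+O(a|w^i|_i).
\end{equation}
We also use the smooth divergence-free field $\bar u:=u_g+\eta_\ell\star\sum_j\phi_j$.

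\begin{proposition}\label{prop:vel}
For every configuration, $\omega_i$ is Lipschitz in $p_i$, and $|V_i|+|\omega_i|+|\na_{p_i}\omega_i|+\|u_N\|_{L^1(\mathcal K)}\lesssim N^2$. If $X\in\mG$, then
\begin{gather}
m(\psi_i)+|w^i|_i+|\na_{p_i}\omega_i|\pc\lambda^{-1}(a/d_i)^3,\label{strength}\\
\|\bar u\|_\infty\lesssim M\log N,\qquad\|\na\bar u\|_\infty\pc1,\qquad|V_i-U_Np_i-\bar u(x_i)|\pc(a/d_i)^2,\label{trans}
\end{gather}
and
\begin{equation}\label{rot}
\begin{gathered}
\omega_i=J(p_i)\na u_g(x_i)+\frac1\lambda\sum_{j\ne i}W\Big(\frac{x_{ij}}a,p_i,p_j\Big)+r_i,\\
\sum_i|r_i|\pc\frac1\lambda\sum_i(a/d_i)^3(a/d_i')^3.
\end{gathered}
\end{equation}
\end{proposition}

\begin{proof}
$\bullet$ \emph{Strengths.} With $m_j:=m(\psi_j)$ we have $m_i\lesssim|w^i|_i\lesssim1+\sum_j(\lambda^{-1}+m_j)t_{ij}$. In general, Lemma \ref{lem:refl}(i) gives $m_j\lesssim\sqrt N\lambda^{-1}\log N\lesssim N\log N$, which implies the crude bounds on $V_i$, $\omega_i$ and $u_N$. On $\mG$, Lemma \ref{lem:refl}(iii) gives $m_j\pc\lambda^{-1}$. Together with \eqref{scales} and \eqref{tsums}, this bounds the first two terms of \eqref{strength}.

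\smallskip\noindent$\bullet$ \emph{Dependence on $p_i$.} Rotate swimmer $i$ about $x_i$ by a rotation $O$ of angle $\theta$, and mark the new objects with a prime. If $O_*$ denotes the action on fields, then $v_i'=O_*v_i$, $S_i'=O_*S_iO_*^{-1}$ and $\mR_i'=O\mR_iO_*^{-1}$. Since $\|\na(O_*^{-1}w^i-w^i)\|_{L^\infty(B_i)}\lesssim\theta|w^i|_i$, we get $|\mR_i'w^i-\mR_iw^i|\lesssim\theta|w^i|_i$. By Lemma \ref{lem:refl}(ii), the field $z:=v_i'+S_i'w^i-\phi_i$ satisfies
\[
\|\na z\|_{L^\infty(B_k)}\lesssim\theta(\lambda^{-1}+|w^i|_i)t_{ik},\qquad k\ne i.
\]
Now $u_N+z$ is rigid on $K_i'$, with rate of turning $\mR_i'w^i$. Hence $u_N'-u_N-z$ is the image under $S'$ of the data $z$ on $B_k$, $k\neq i$, and $0$ on $B_i$. This field is rigid on $K_i'$, and its constant gradient there is bounded by Lemma \ref{lem:refl}(i). Therefore
\[
|\omega_i'-\omega_i|\lesssim\theta|w^i|_i+\theta(\lambda^{-1}+|w^i|_i)\Big(\sum_kt_{ik}^2\Big)^{1/2}\lesssim\theta\Big(|w^i|_i+\lambda^{-1}\sum_kt_{ik}\Big).
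\]
This gives both bounds on $\na_{p_i}\omega_i$.

\smallskip\noindent$\bullet$ \emph{Translations.} Let $\kappa_j:=1+\lambda m_j$. By Lemma \ref{lem:refl}(ii),
\[
|\na^k\phi_j|\lesssim\frac{\kappa_j}N|x-x_j|^{-2-k}\ \text{ outside }B_j^+,\qquad|\na^k\eta_\ell\star\phi_j|\lesssim\frac{\kappa_j}N(\ell+|x-x_j|)^{-2-k}.
\]
By Lemma \ref{lem:refl}(iii), the mean of $\kappa_j$ over a cluster is $O(\log N)$. Clusters have diameter at most $\ell$, so \eqref{sums} gives the bounds on $\bar u$. In $w^i(x_i)-\bar u(x_i)$, the $O(n)$ swimmers within distance $4\ell$ contribute $\pc N^{-1}d_i^{-2}$. The others contribute $\pc\ell N^{-1}\sum(\ell+|x_{ij}|)^{-3}\pc\ell\pc N^{-1}\ell^{-2}$. Also $a|w^i|_i\pc N^{-1}d_i^{-2}$. As $N^{-1}\lesssim a^2$, \eqref{trans} follows from \eqref{single}.

\smallskip\noindent$\bullet$ \emph{Rotations.} The flow of swimmers $i$ and $j$ alone, with $g=0$, is $v_i+v_j+\psi_i^j+\psi_j^i$, where $\psi_i^j\in\mN_i$ and $m(\psi_i^j)\lesssim\lambda^{-1}t_{ij}$. By scaling, $\mR_i(v_j+\psi_j^i)=\lambda^{-1}W(x_{ij}/a,p_i,p_j)$. Set
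\[
\bar\psi_i:=\psi_i-S_iu_g-\sum_{j\ne i}\psi_i^j,\qquad\bar w_k:=\sum_{i\ne k}\Big(S_iu_g+\sum_{j\ne i,k}\psi_i^j\Big).
\]
Then
\[
u_N=(u_g+S_ku_g)+v_k+\sum_{j\ne k}(v_j+\psi_k^j+\psi_j^k)+\bar w_k+\sum_i\bar\psi_i.
\]
The left side and the first three groups on the right are rigid on $K_k$, so $\sum\bar\psi_i=S\bar w$. By \eqref{faxen} and \eqref{single}, $r_k=O(a)+\mR_k(\bar w_k+\sum_{i\ne k}\bar\psi_i)$. Lemma \ref{lem:refl}(iii) now yields
\[
\sum_k|r_k|\pc Na+\sum_k|\bar w_k|_k\lesssim Na+\sum_{i,k}t_{ik}+\lambda^{-1}\sum_i\sum_{j\ne k}t_{ij}t_{ik}.
\]
We conclude by \eqref{tsums}, since $a\lesssim\lambda\pc(a/d_i')^3\le(a/d_i)^3$.
\end{proof}

\section{Bound of the density -- proof of Theorem \ref{thm:density}}\label{sec:density}

Let $\tau$ be the exit time of $X(t)$ from $\mG$. By \eqref{H2}, $X(0)\in\mG$. We prove that
\begin{equation}\label{exit}
\PP(\tau\le T)\lesssim N^{-k}\qquad\text{for every }k.
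\end{equation}
Since $\delta$ is arbitrarily small and $\ell\ge N^{-1/3}$, this implies Theorem \ref{thm:density}.

\subsection{Control of the collisions}

We use the fact that a collision increases the sum of the mutual distances. Such monotone functionals are classical for hard spheres, see \cite{Ill}. Ours is a localized interaction functional of Morawetz type. Define a measure on $[0,T]\times\R^3$ by
\[
\pi(\mathrm ds,\mathrm dy):=1_{s\le\tau}\,\frac aN\sum_i\delta_{x_i(s)}(\mathrm dy)\Big(\frac{\mathrm ds}{d_i}+\sum_{j\ne i}\mathrm dL_{ij}\Big).
\]

\begin{lemma}\label{lem:coll}
We have $\E\sup_{t\le T}|X|^2+\E\sum L_{ij}(T)\lesssim N^5$. With probability $1-O(N^{-k})$, the mass of $\pi$ is at most $N^{5+k}$, and $\pi(I\times B)\pc\lambda^{1/3}\ell^5$ for all intervals $I$ of length $\ell^2$ and balls $B$ of radius $\ell$.
\end{lemma}

\begin{proof}
In It\^o's formula, the coefficient of $\mathrm dL_{il}$ is the derivative $\partial_{il}:=e\cdot(\na_{x_i}-\na_{x_l})$, where $e=x_{il}/b$. Note that $x_{ij}-x_{lj}=be$.

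Let $\mM_0:=|X|^2-\sum_{i<j}|x_{ij}|\ge\frac12(|X|^2-N^3)$. The convexity of the norm gives $\partial_{il}\mM_0\le2b-2\le-1$. The drift of $\mM_0$ is at most $\frac12|X|^2+CN^5$, and its bracket grows at a rate $O(|X|^2+N^3)$. The inequalities of Burkholder--Davis--Gundy and Gronwall give the first claim. The bound on the mass of $\pi$ follows by Markov's inequality.

Now fix $I$ and $B=B(y,\ell)$. Let $h_0\ge0$ be smooth on $[0,\infty)$, equal to $2-r$ on $[0,1]$ and to $0$ on $[3,\infty)$. Set
\[
h(x):=\ell h_0(|x|/\ell),\qquad\zeta_i:=\exp\big(-\sqrt{1+|x_i-y|^2/\ell^2}\big),\qquad\mM:=\sum_{i<j}(\zeta_i+\zeta_j)h(x_{ij}).
\]
Up to time $\tau$ we have $\sum\zeta_i\lesssim n$ and $0\le\mM\lesssim n^2\ell$. At a contact, $\partial_{il}\mM$ has three parts.
\begin{itemize}
\item Differentiating $h(x_{il})$ gives $-2(\zeta_i+\zeta_l)$.
\item For a third swimmer $j$, we have $(\na h(x_{ij})-\na h(x_{lj}))\cdot e\le Cb/\ell$, because $h-C|x|^2/\ell$ is concave. Also $|\zeta_i-\zeta_l|\lesssim\zeta_ib/\ell$. The $O(n)$ relevant swimmers thus contribute at most $C\zeta_inb/\ell$.
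\item Differentiating the weights gives $e\cdot(H_i\na\zeta_i-H_l\na\zeta_l)$, where $H_i:=\sum_{j\ne i}h(x_{ij})\lesssim n\ell$ and $|H_i-H_l|\lesssim nb$. This is $O(\zeta_inb/\ell)$.
\end{itemize}
Since $nb/\ell\to0$, we obtain $\partial_{il}\mM\le-(\zeta_i+\zeta_l)$.

Next, $\Delta h=-2/|x|$ for $|x|\le\ell$, so $\Delta_X\mM\le-4\sum\zeta_i/d_i+Cn^2/\ell$. We have $|\na_{x_i}\mM|\lesssim n\zeta_i$, and $|V_i|\pc1$ by \eqref{trans}. So the drift contributes $O(n^2/\ell)$, and the martingale part has bracket $O(n^3\ell^2)$ on $I\cap[0,\tau]$. Its increment is therefore at most $n^2\ell$, outside an event of probability $e^{-cn}$. Outside this event, It\^o's formula gives
\[
\pi(I\times B)\lesssim\frac aN\,n^2\ell\pc\lambda^{1/3}\ell^5.
\]
Finally, $\sup|X|\le N^{3+k}$ with probability $1-O(N^{-k})$. A union bound over polynomially many cylinders $I\times B$ concludes the proof.
\end{proof}

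\subsection{Proof of \eqref{exit}}

We use a mild formulation for the mollified density, as in \cite{FLO}, and subtract its irregular part, as in \cite{DPD}. Let $\Gamma_t$ be the heat kernel of $D_0\Delta$ and $\rho^\ell(t,x):=\frac1N\sum_i\Gamma_{\ell^2}(x-x_i(t))$. It\^o's formula for $\Gamma_{t-s+\ell^2}(x-x_i(s))$ gives, for $t\le\tau$,
\[
\rho^\ell=\tilde\rho+Y_1+Y_2+Y_3,\qquad\tilde\rho(t):=\Gamma_t\star\rho^\ell(0)-\int_0^t\dv\Gamma_{t-s}\star(\bar u\rho^\ell+\mathbf j)\dd s,
\]
where
\[
\mathbf j:=\frac1N\sum_i\Gamma_{\ell^2}(x-x_i)\big(U_Np_i+\bar u(x_i)-\bar u(x)\big).
\]
Each $Y_m$ has the form $-\frac1N\sum_i\int_0^{t\wedge\tau}\na\Gamma_{t-s+\ell^2}(x-x_i)\cdot\mathrm dy_i$, where $\mathrm dy_i$ is respectively
\[
\big(V_i-U_Np_i-\bar u(x_i)\big)\dd s,\qquad\sum_{j\ne i}\frac{x_{ij}}b\dd L_{ij},\qquad\sqrt{2D_0}\dd\beta_i.
\]
By \eqref{trans}, $|\mathbf j|\le C\rho^\ell+\mathbf j'$ with $\|\mathbf j'\|_{L^1\cap L^\infty}\pc\ell$.

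Let $r:=(t-s+\ell^2)^{1/2}$. In $Y_2$, the two pushes of a collision are opposite, which gains a factor $b/r$. With \eqref{trans} we get
\[
|Y_1|+|Y_2|\pc\int_{[0,t]\times\R^3}r^{-5}e^{-|x-y|/r}\,\pi(\mathrm ds,\mathrm dy).
\]
On the event of Lemma \ref{lem:coll}, summing over cylinders bounds this by $\pc\lambda^{1/3}\int_0^tr^{-2}\dd s+\lambda^{1/3}\pc\lambda^{1/3}$. Its $L^1$ norm is $\pc\ell^{-2}N^{5+k}$. Hence $\sup_t\|Y_1+Y_2\|_{L^q}\le M^{-2}$ if $q$ is large in terms of $k$.

Before $\tau$ we have $N^{-2}\sum_i|\na\Gamma_{r^2}(x-x_i)|^2\lesssim MN^{-1}r^{-5}$ in $L^1\cap L^\infty$, and the same bound with $r^{-9}$ for $\partial_t\na\Gamma$. Since $M/(N\ell^3)=M^{-6}$, the stochastic integral $Y_3(t,x)-Y_3(t',x)$ has a bracket bounded in $L^1_x\cap L_x^\infty$ by $CM^{-6}\min(1,|t-t'|/\ell^2)$. For $q\ge4$ it follows that
\[
\E\|Y_3(t)-Y_3(t')\|_{L^q}^q\lesssim M^{-3q}\ell^{-4}|t-t'|^2.
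\]
By Kolmogorov's criterion, $\PP(\sup_t\|Y_3\|_{L^q}>M^{-2})\lesssim\ell^{-4}M^{-q}$. We fix $q>2/\delta$ so large that this is $O(N^{-k})$.

Thus, with probability $1-O(N^{-k})$, the sum $Y:=Y_1+Y_2+Y_3$ satisfies $\sup_t\|Y\|_{L^q}\le2M^{-2}$. Before $\tau$,
\[
\partial_t\tilde\rho+\bar u\cdot\na\tilde\rho-D_0\Delta\tilde\rho=-\dv(\bar uY+\mathbf j),\qquad|\bar uY+\mathbf j|\le C|\tilde\rho|+\mathbf j'',\quad\|\mathbf j''\|_{L^q}\le1,
\]
where we used $\|\bar u\|_\infty\lesssim M\log N$. We multiply by $|\tilde\rho|^{q-2}\tilde\rho$. The transport term vanishes because $\dv\bar u=0$, and Young's inequality gives $\frac{\mathrm d}{\mathrm dt}\|\tilde\rho\|_{L^q}^q\lesssim\|\tilde\rho\|_{L^q}^q+1$. By \eqref{H2}, we deduce $\|\rho^\ell(t)\|_{L^q}\lesssim\log N$ for $t\le\tau\wedge T$.

If $\tau\le T$, then $\rho^\ell(\tau)\gtrsim M$ on a ball of radius $\ell$, so $\|\rho^\ell(\tau)\|_{L^q}\gtrsim MN^{-1/q}\ge N^{\delta/2}$. For large $N$ this is a contradiction. \qed

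\section{Local equilibrium}\label{sec:local}

We now average the interactions by means of the entropy production, following the idea of Guo, Papanicolaou and Varadhan \cite{GPV}.

\subsection{The law of the swimmers}

Let $t_0:=N^{-10}$. From now on we condition on the event that $\sqrt{2D_0}|\beta_i(t)|\le a/4$ for all $i$ and $t\le t_0$. Its complement has probability $O(N^{-k})$ for all $k$, so this affects neither \eqref{exit} nor the conclusion of Theorem \ref{thm:main}. On this event, each centre moves by at most $a/2$ before $t_0$, and by \eqref{H2} there is no contact.

The Girsanov density of the drift on $[0,t_0]$ has second moment at most $e^{CN^5t_0}\le2$, and the free heat kernel at time $t_0$ is at most $N^{CN}$. By the Cauchy--Schwarz inequality, the configuration at time $t_0$ has a density with $\|F(t_0)\|_{L^2}\le N^{CN}$.

The domain $\{|x_{ij}|>b\}$ is Lipschitz, since dilations are transversal to all the constraints. The driftless process is thus the diffusion of the Neumann Dirichlet form \cite{BH,FT}. As the drift is bounded, the density $F\in C([t_0,T];L^2)\cap L^2(t_0,T;H^1)$ is the variational solution of the Fokker--Planck equation:
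\begin{equation}\label{FP}
\frac{\mathrm d}{\mathrm dt}\int\Phi F=\int F\partial_t\Phi+\sum_i\int\na_{x_i}\Phi\cdot(V_iF-D_0\na_{x_i}F)+\na_{p_i}\Phi\cdot(\omega_iF-D_r\na_{p_i}F).
\end{equation}
We set
\[
\mI(t):=\frac1N\sum_i\int\frac{|\na_{x_i}F|^2}F,\qquad\mJ:=1+\mI,\qquad\av{\chi(d,d')}:=\frac1N\sum_i\E\,\chi(d_i,d_i').
\]
Testing \eqref{FP} with $\log(1+F/\kappa)$ and letting $\kappa\to0$ shows that $\mI$ is integrable in time, and that
\begin{equation}\label{entropy}
\Big[\frac1N\int F\log F\Big]_{t_0}^T+D_0\int_{t_0}^T\mI\le\frac1N\sum_i\int_{t_0}^T\!\!\int\big(V_i\cdot\na_{x_i}F-F\dv_{p_i}\omega_i\big).
\end{equation}
By \eqref{exit}, a polynomially bounded function supported outside $\mG$, integrated against $F$ or $|\na_{x_i}F|$, gives $O(N^{-k}\mJ)$ for all $k$. We call such terms \emph{negligible}.

\subsection{Close encounters}

Fix a time with $\mI<\infty$ and an index $i$, and freeze all variables except $x=x_i$. Then $s:=\sqrt F$ belongs to $H^1(\mO)$, where $\mO$ is the complement of the obstacles $\overline{B(x_j,b)}$, $j\ne i$. We call $\hat X:=(x_j)_{j\ne i}$ \emph{good} if it has at most $n$ points in each closed ball of radius $\ell$. This holds when $X\in\mG$. We denote by $\Av$ the integral over the frozen variables with $\hat X$ good, averaged over $i$. We write $\hat d_j\ge d_j$ for the analogue of $d_j$ in $\hat X$.

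We cover the obstacles by the merging procedure of \cite{Jer,San}. Start from the closed balls of radius $2b$ around the $x_j$. As long as two balls meet, replace them, in a fixed order, by a ball containing both whose radius is the sum of the radii. For good $\hat X$ no ball collects more than $n$ of the initial ones, since the first to do so would have radius at most $4nb<\ell$. We obtain disjoint \emph{cells} $\overline{B(c,r)}$ of diameter less than $r_*:=5nb$. Their \emph{cores} $\overline{B(c,r-b)}$ contain all the obstacles. The core of a cell with a single point is the obstacle itself.

In each cell, subtract from $s$ its mean over the shell between core and cell, reflect across the boundary of the core, cut off at depth $b/2$, and add the mean again. By Poincar\'e's inequality in the shell, this defines $\tilde s\in H^1(\R^3)$, equal to $s$ outside the cores, with
\[
\|\tilde s\|_{L^2(\mathrm{cell})}\pc\|s\|_{L^2(\mathrm{shell})},\qquad\|\na\tilde s\|_{L^2(\mathrm{cell})}\pc\|\na s\|_{L^2(\mathrm{shell})}.
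\]
For $r\le\ell$, the Sobolev--Poincar\'e inequality gives
\[
\int_{B(x_j,r)}\tilde s^2\lesssim r^2\int_{B(x_j,\ell)}|\na\tilde s|^2+\frac{r^3}{\ell^3}\int_{B(x_j,\ell)}\tilde s^2,
\]
and the last integral is $\pc\int_{\mO\cap B(x_j,2\ell)}F$. The balls $B(x_j,\ell)$ overlap at most $n$ times, and each $j$ has $O(n)$ indices $i$ within distance $2\ell$. Hence, for every nonincreasing $\chi$ with values in $[0,1]$,
\begin{equation}\label{sob}
\Av\sum_{j\ne i}\chi(\hat d_j)\int_{B(x_j,r)}\tilde s^2\pc r^2\mI+Nr^3\av{\chi(d)}.
\end{equation}

\begin{lemma}\label{lem:close}
For $b\le r<\ell$ we have $\av{1_{d\le r}}\pc Nr^3+r^2\mI$ and $\av{1_{d'\le r}}\pc(Nr^3)^2+r^2\mI$. Consequently,
\begin{equation}\label{close}
\av{(a/d)^3}\pc\lambda+\lambda^2\mI,\qquad\av{1_{d'\le r_*}}\pc\lambda^2\mJ,\qquad\av{(a/d)^3(a/d')^3}\pc\lambda^{4/3}\mJ.
\end{equation}
\end{lemma}

\begin{proof}
A swimmer may be caged inside a core, where \eqref{sob} says nothing about $F$. We therefore count each group of close swimmers through its highest member.

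Since powers of $n$ may be lost, we can assume $2r_*\le r\le\ell/(5n)$. Let $X\in\mG$ and $m\in\{1,2\}$. The components for the relation $|x_{ij}|\le r$ have at most $n$ elements. A swimmer with $m$ neighbours within $r$ lies in a component with at least $m+1$ elements. Let $x_i$ be the highest centre of this component in the direction $e_3$. It has $m$ neighbours within $2r$. Moreover the segment $x_i+[0,r_*]e_3$ lies in $\mO$: going up increases the distances inside the component, and the other centres are farther than $r$.

So the number of swimmers with $m$ neighbours within $r$ is at most $n\,\sharp\{i:x_i\in A_m\}$. Here $A_m=A_m(\hat X)$ is the set of $x$ having $m$ points of $\hat X$ within $2r$ and such that $x+[0,r_*]e_3\subset\mO$.

Such a segment has a portion of length $b$ outside the cores, because if it meets a core it must cross the shell. Hence, for almost every $x\in A_m$,
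\[
s(x)^2\le\int_0^{r_*}\Big(\frac2b\tilde s^2+2r_*|\na s|^2\Big)(x+ze_3)\dd z.
\]
These segments lie in the union of the $B(x_j,3r)$. For $m=2$, only the $j$ with $\hat d_j\le4r$ are needed. We integrate over $A_m$ and apply \eqref{sob}, with $\chi=1$ if $m=1$ and $\chi=1_{[0,4r]}$ if $m=2$. This gives the first bound, and then the second.

The first two estimates in \eqref{close} follow from $a^2\lesssim\lambda^2$, with a dyadic sum for the first. For the third, take $r=a\lambda^{-1/9}$ in $\av{(a/d)^3(a/d')^3}\le(a/r)^3\av{(a/d)^3}+\av{1_{d'\le r}}$.
\end{proof}

\begin{proposition}\label{prop:fisher}
We have $\int_{t_0}^T\mJ\dd t\pc1$.
\end{proposition}

\begin{proof}
By Jensen's inequality, $\int F\log F\le\log\|F\|_{L^2}^2\lesssim N\log N$ at time $t_0$. By the moment bound of Lemma \ref{lem:coll}, $\int F\log F\ge-CN\log N$ at time $T$. By \eqref{strength}, \eqref{trans} and \eqref{close}, the right side of \eqref{entropy} is $\pc\int_{t_0}^T(\mI^{1/2}+1+\lambda\mI)$. The terms in $\mI$ are absorbed by the left side.
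\end{proof}

\subsection{Averaging of the interactions}

The first lemma shows that collisions do not contribute to the limit, although their effect on the position of a given swimmer is not small in absolute value.

\begin{lemma}\label{lem:bdry}
Let $\Phi$ be defined for all positions, with $|\na_{x_i}\Phi|+|\na^2_{x_i}\Phi|\le\Lambda/N$. Then
\[
\Big|\sum_i\int\big(\na_{x_i}\Phi\cdot\na_{x_i}F+F\Delta_{x_i}\Phi\big)\Big|\pc\Lambda\lambda^{1/2}\mJ.
\]
\end{lemma}

\begin{proof}
Freeze all variables except $x=x_i$, and let $\mathbf v(x):=\na_{x_i}\Phi$. For a cell with centre $c$, let $\chi_c$ be a cutoff supported in the cell and equal to $1$ near the core, with $|\na\chi_c|\lesssim1/b$. Set
\[
\mathbf w:=\sum_c\Big[\chi_c\,(\mathbf v-\mathbf v(c))+\frac12\operatorname{curl}\big(\chi_c\,\mathbf v(c)\times(x-c)\big)\Big].
\]
Then $\mathbf w=\mathbf v$ near the obstacles, so
\[
\int_\mO(\mathbf v\cdot\na F+F\dv\mathbf v)=\int_\mO(\mathbf w\cdot\na F+F\dv\mathbf w).
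\]
For good $\hat X$ we have $|\mathbf w|+|\dv\mathbf w|\lesssim n\Lambda N^{-1}1_{d_i\le r_*}$. The total contribution is $\pc\Lambda(\av{1_{d\le r_*}}^{1/2}\mI^{1/2}+\av{1_{d\le r_*}})$, and Lemma \ref{lem:close} applies. For the other $\hat X$, the construction works with $N$ in place of $n$ and gives a negligible term.
\end{proof}

\begin{lemma}\label{lem:repl}
Let $\ell\le\eps\le1$, and let $\mW(x,p,q)=\dv_x\Xi(x,p,q)$ satisfy
\begin{equation}\label{kernel}
|\mW|\lesssim|x|^{-3}1_{|x|\ge b}+\eps^{-3}1_{|x|<b},\qquad|\Xi|\lesssim(a+|x|)^{-2}\min\big(1,(\eps/|x|)^{1/2}\big).
\end{equation}
Let $\Psi_i$ be defined for all positions, with $|\Psi_i|+|\na_{x_i}\Psi_i|\le\Lambda$. Then
\[
\Big|\frac1{N^2}\sum_{i\ne j}\E\,\Psi_i\cdot\mW(x_{ij},p_i,p_j)\Big|\pc\frac{\eps^{1/2}}N\sum_i\int\big(|\na_{x_i}\Psi_i|F+|\Psi_i||\na_{x_i}F|\big)+\Lambda\lambda^{1/2}\mJ.
\]
\end{lemma}

\begin{proof}
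We argue component by component. Let $\Sigma(x):=\frac1N\sum_{j\ne i}\Xi(x-x_j,p_i,p_j)$. Up to a negligible term, the quantity to estimate is $\Av\int_\mO\Psi_i s^2\dv\Sigma$.

We first replace it by $\Av\int_{\R^3}\Psi_i\tilde s^2\dv\Sigma$. In the core containing $x_j$ we have $|\dv\Sigma|\pc\lambda^{-1}(a/\hat d_j)^3$. For a core with one point, this follows from \eqref{tsums} and $N^{-1}\eps^{-3}\le1$. For the other cores, it follows from $|\dv\Sigma|\pc\lambda^{-1}$ and $\hat d_j\le r_*$. Also, a point of $\mO$ inside a core has $d_i'\le r_*$. By \eqref{sob} and \eqref{close}, the replacement costs
\[
\pc\frac\Lambda\lambda\Big(\av{1_{d'\le r_*}}+\Av\sum_{j\ne i}(a/\hat d_j)^3\int_{B(x_j,r_*)}\tilde s^2\Big)\pc\Lambda\lambda\mJ.
\]

We now integrate by parts in $\R^3$, and are left with $\Av\int|\Sigma||\na(\Psi_i\tilde s^2)|$. By \eqref{sums} and $N^{-1}\lesssim a^2$,
\[
|\Sigma|\pc\eps^{1/2}+\vartheta^2,\qquad\vartheta(x):=\frac a{a+\min(\ell,\operatorname{dist}(x,\hat X))}.
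\]
Outside the cores $\tilde s^2=F$, and the part $\eps^{1/2}$ gives the first term of the claim. In the cores, $\eps^{1/2}\le1\pc\vartheta^2$. What remains is therefore
\[
\pc\Lambda\Big(\Av\int\vartheta^4\tilde s^2\Big)^{1/2}\Big(\Av\int\tilde s^2+|\na\tilde s|^2\Big)^{1/2}\pc\Lambda(\lambda\mJ)^{1/2}\mJ^{1/2},
\]
where we used a dyadic sum of \eqref{sob} with $\chi=1$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Let $\mathcal H:=L^2(\R^3;H^{-4}(\mS^2))$, with norm $\|\cdot\|$ and scalar product $(h,h')=\int h'(1-\Delta_p)^{-4}h$. We write $|h(x)|$ for the norm in $H^{-4}(\mS^2)$, and recall that $H^4(\mS^2)\subset C^2(\mS^2)$. Let
\[
\mB(f):=-\dv_x\big((U_0p+u[f])f\big)-\dv_p(\omega[f]f).
\]
The following is proved in Appendix \ref{app:pde}.

\begin{proposition}\label{prop:pde}
For any smooth kernel $\mA$ and any $T$, system \eqref{limit} has a unique solution with values in probability measures and bounded in $(H^1\cap W^{1,\infty})(\R^3;H^{-4}(\mS^2))$ on $[0,T]$. It belongs to $C^{1/2}([0,T];\mathcal H)$ and has a bounded first moment. For every nonnegative $f'\in H^1(\R^3;H^{-4}(\mS^2))$, the difference $h:=f'-f(t)$ satisfies
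\begin{equation}\label{stab}
\big(h,\mB(f')-\mB(f)\big)\le\frac{D_0}2\|\na_xh\|^2+C\big(\|h\|^2+\|h\|^6\big).
\end{equation}
\end{proposition}

As in Oelschl\"ager's method \cite{Oel}, we compare $f$ with a mollified empirical measure. Let $\eps:=N^{-\theta}\ge\ell$, with $\theta\in(0,1/4)$ chosen below, and
\[
f_\eps:=\frac1N\sum_i\eta_\eps(x-x_i)\delta_{p_i},\qquad h:=f_\eps-f,\qquad\varphi:=(1-\Delta_p)^{-4}h,\qquad Q:=\|h\|^2.
\]
We test \eqref{FP} with $\Phi:=\Theta(Q)$, where $\Theta(Q):=1-(1+Q)^{-2}$. This function is concave and comparable to $\min(1,Q)$, and $\Theta'(Q)(Q+Q^3)\lesssim\Theta(Q)$.

Below, $\eps^{-C}$ denotes a power with a numerical exponent. The norm of $h$ in $(H^1\cap W^{1,\infty})(\R^3;H^{-4})$ is $O(\eps^{-C})$, and that of its first two derivatives with respect to $(x_i,p_i)$ is $O(\eps^{-C}/N)$. Let $\rho_\eps:=\int f_\eps\dd p$. On $\mG$ we have $\rho_\eps+|h|\lesssim M$, and hence
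\begin{equation}\label{grad}
\frac1N\sum_i\int\eta_\eps(z)|\na_xh(x_i+z)|\dd z=\int\rho_\eps|\na_xh|\pc\|\na_xh\|.
\end{equation}

\noindent$\bullet$ \emph{Evolution of $\E\Phi$.} We integrate the diffusion terms of \eqref{FP} by parts, using Lemma \ref{lem:bdry}. The terms containing $\Theta''$ are nonpositive. Those in which both factors $h$ of $Q$ are differentiated sum to $O(\eps^{-C}/N)$. Using the equation for $f$ and $(h,\Delta_ph)\le0$, we obtain
\begin{align*}
\frac{\mathrm d}{\mathrm dt}\E\Phi\le{}&2\,\E\,\Theta'(Q)\Big[-D_0\|\na_xh\|^2+\big(h,\mB(f_\eps)-\mB(f)\big)+T_0+T_1+T_2\Big]\\
&+CN^{C_0\delta}\eps^{-C}\lambda^{1/2}\mJ,
\end{align*}
where
\begin{align*}
T_0&:=(U_N-U_0)\int f_\eps\;p\cdot\na_x\varphi,\\
T_1&:=\frac1N\sum_i\int\eta_\eps(z)\big(V_i-U_Np_i-u[f_\eps](x_i+z)\big)\cdot\na_x\varphi(x_i+z,p_i)\dd z,\\
T_2&:=\frac1N\sum_i\int\eta_\eps(z)\big(\omega_i-\omega[f_\eps](x_i+z,p_i)\big)\cdot\na_p\varphi(x_i+z,p_i)\dd z.
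\end{align*}
Since $\|\rho_\eps\|_{L^2}\lesssim1+\|h\|$, we have $|T_0|\lesssim|U_N-U_0|(1+\|h\|)\|\na_xh\|$.

\smallskip\noindent$\bullet$ \emph{Translations.} For $|z|\le\eps$ and $j\ne i$,
\[
\Big|v_j(x_i)-\frac1N\eta_\eps\star v_\infty[p_j](x_{ij}+z)\Big|\lesssim\frac{\min(1,(\eps/|x_{ij}|)^{1/2})}{N|x_{ij}|^2}.
\]
On $\mG$, \eqref{strength} gives $|\psi_j(x_i)|\pc N^{-1}(a/d_j)^3|x_{ij}|^{-2}$. With \eqref{sums} and \eqref{single} we find
\[
|V_i-U_Np_i-u[f_\eps](x_i+z)|\pc\eps^{1/2}+(a/d_i)^2+\frac1N\sum_{j\ne i}\frac{(a/d_j)^3}{|x_{ij}|^2}.
\]
We have $\frac1N\sum_{i\ne j}|x_{ij}|^{-2}\pc1$ for each $j$, and $\av{(a/d)^2}\pc\lambda^{2/3}\mJ$ by \eqref{close}. Using \eqref{grad}, we get
\begin{equation}\label{T1}
\big|\E\,\Theta'(Q)T_1\big|\pc\eps^{1/2}\,\E\,\Theta'(Q)\|\na_xh\|+\eps^{-C}\lambda^{2/3}\mJ.
\end{equation}

\noindent$\bullet$ \emph{Rotations.} This is where $\mA$ appears. By \eqref{rot},
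\[
\omega_i-\omega[f_\eps](x_i+z,p_i)=r_i+O\Big(\eps+\frac1{N\eps^3}\Big)+\frac1N\sum_{j\ne i}\mW_z(x_{ij},p_i,p_j),
\]
where
\[
\mW_z(x,p,q):=a^{-3}W\Big(\frac xa,p,q\Big)1_{|x|\ge b}-J(p)\na\eta_\eps\star v_\infty[q](x+z)-\mA(p,q)\eta_\eps(x+z).
\]
We claim that $\mW_z$ satisfies \eqref{kernel} uniformly in $|z|\le\eps$. The first bound is clear. For the second, let $\tilde v$ be $v_\infty[q]$ multiplied by a smooth cutoff that vanishes near $0$ and equals $1$ for $|y|\ge1$. By Lemma \ref{lem:W}, the function $W_1:=W1_{|y|\ge R}-J(p)\na\tilde v$ is $O((1+|y|)^{-4})$. For $r\ge1$,
\[
\int_{|y|<r}\na\tilde v=-\frac3{8\pi}\int_{\mS^2}(\sigma(q):y\otimes y)\,y\otimes y\dd y=-\frac15\sigma(q).
\]
As $J(p)\sigma(q)=\alpha\xi(p\cdot q)(q-(p\cdot q)p)$, definition \eqref{defA} says exactly that $\int W_1=\mA$. Now
\[
\mW_z=J(p)\na\Big[a^{-2}\tilde v\Big(\frac xa\Big)-\eta_\eps\star v_\infty[q](x+z)\Big]+\Big[a^{-3}W_1\Big(\frac xa\Big)-\mA\,\eta_\eps(x+z)\Big].
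\]
The first bracket is $O((a+|x|)^{-2})$, and $O(\eps|x|^{-3})$ for $|x|\ge4\eps$. The second has zero integral and is $O(a(a+|x|)^{-4}+\eps^{-3}1_{|x|\le2\eps})$. Its image under $\na\Delta^{-1}$ is therefore $O((a+|x|)^{-2})$, and $O((\eps+a\log(|x|/a))|x|^{-3})$ for $|x|\ge4\eps$. This proves the claim.

We apply Lemma \ref{lem:repl} to $\Psi_i:=\Theta'(Q)\na_p\varphi(x_i+z,p_i)$, with $\Lambda\lesssim\eps^{-C}$. We have
\[
|\na_{x_i}\Psi_i|\lesssim\Theta'(Q)|\na_xh(x_i+z)|+\eps^{-C}/N,
\]
and $|\Psi_i|\lesssim M$ on $\mG$. We integrate in $z$ and use \eqref{grad}. The $r_i$ are estimated by \eqref{rot} and \eqref{close}. This gives
\begin{equation}\label{T2}
\big|\E\,\Theta'(Q)T_2\big|\pc\eps^{1/2}\,\E\,\Theta'(Q)\|\na_xh\|+\big(\eps^{1/2}+\eps^{-C}\lambda^{1/3}\big)\mJ.
\end{equation}

\noindent$\bullet$ \emph{Conclusion.} By \eqref{stab}, \eqref{T1}, \eqref{T2} and Young's inequality,
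\[
\frac{\mathrm d}{\mathrm dt}\E\Phi\lesssim\E\Phi+|U_N-U_0|^2+N^{C_0\delta}\big(\eps^{1/2}+\eps^{-C}\lambda^{1/3}\big)\mJ.
\]
For $t\le t_0$, the mean displacements of $x_i$ and $p_i$ are $O(a)$. By \eqref{H1} and the regularity of $f$, we then have $\E\Phi\lesssim\E\|h\|\lesssim\eps+\eps^{-C}N^{-\gamma}$. We choose $\theta$ so that $\eps^{-C}N^{-\gamma/3}\le\eps$, and then $\delta$ small. Gronwall's lemma and Proposition \ref{prop:fisher} yield
\begin{equation}\label{Qbound}
\sup_{t\le T}\E\min(1,Q)\lesssim\eps^{1/4}+|U_N-U_0|^2.
\end{equation}

Take a bounded Lipschitz test function, truncate it to $|x|\le L$, and mollify it in $p$ at scale $1/L$. Since $f$ has a first moment and both measures have mass one, we get $d_{BL}(f_\eps,f)\lesssim L^{11/2}Q^{1/2}+L^{-1}$ for $L\ge1$. Thus $d_{BL}(f_N,f)\lesssim\eps+\min(1,Q)^{1/13}$.

For the fluid, Lemma \ref{lem:refl}(ii) and \eqref{strength} give on $\mG$
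\[
\|u_N-u[f_N]\|_{L^1(\mathcal K)}\lesssim\frac1N\sum_j\big(a\log N+\lambda m(\psi_j)\big)\pc\frac1N\sum_j(a/d_j)^3.
\]
The time integral of its expectation is $\pc\lambda$, by \eqref{close} and Proposition \ref{prop:fisher}. Finally $\|u[f_N]-u[f_\eps]\|_{L^1(\mathcal K)}\lesssim\eps^{1/2}$ and $\|u[f_\eps]-u[f]\|_{L^1(\mathcal K)}\lesssim\min(1,Q^{1/2})$. The theorem follows from \eqref{Qbound}. \qed

\section{Comments on the results}\label{sec:comments}

\begin{proof}[Proof of Theorem \ref{thm:DSS}]
(i) For a ball, $\xi=0$, and the fluid domain does not depend on the orientations. By linearity, $W=(\Omega^1(y,p)+\Omega^2(y,q))p$, where the skew matrices $\Omega^1,\Omega^2$ are produced by the two forces separately. Both are equivariant under $O(3)$. The mean of $\Omega^1(\cdot,p)$ over a sphere $|y|=r$ thus commutes with every orthogonal map fixing $p$. A skew matrix with this property is zero. The same applies to $\Omega^2$, so $\mA=0$.

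(ii) By Lemma \ref{lem:W}, the limit in \eqref{defA} equals $\int_{|y|>R}W^\sharp=O(R^{-3})$. Take $f^0=\rho^0(x)\mu(p)$, where
\[
\int q\otimes q\,\mu(q)\dd q=s_0\,e_3\otimes e_3+\frac{1-s_0}3Id,\qquad s_0\ne0.
\]
Let $\tilde f$ be the DSS solution with this datum, and let $\chi\in C_c^\infty(\R^3)$ equal $1$ on the support of $\rho^0$. Since $f$ and $\tilde f$ are continuous in $\mathcal H$, their weak formulations give
\[
\frac{\mathrm d}{\mathrm dt}\Big|_{t=0}\int\chi(x)p_3^2\,(f-\tilde f)=\|\rho^0\|_{L^2}^2\Big(\frac{2\alpha\xi s_0}5\int p_3^2(1-p_3^2)\mu(p)\dd p+O(R^{-3})\Big),
\]
where $p_3=p\cdot e_3$. This is nonzero if $\alpha\xi\ne0$ and $R$ is large.
\end{proof}

The principal part of $\mA$ is an analogue of the Lorentz local field in dielectrics. Each swimmer sits in a cavity free of other swimmers, and up to $O(R^{-3})$ it responds to the strain $D(u)+\frac15\sigma_1$ instead of $D(u)$. The correction does not disappear with the size of the cavity, because the kernel is homogeneous of degree $-3$. It has the form of a Maier--Saupe torque. For $\xi>0$, it aligns pullers and disaligns pushers.

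The correction is not small. Consider a shear wave $\sigma_1=(k\otimes e+e\otimes k)\cos(k\cdot x)$ with $e\perp k$, the type of mode that carries the pusher instability. The Stokes equation gives $D(u)=-\frac12\sigma_1$, so $D(u)+\frac15\sigma_1=\frac35D(u)$. For large $R$, the feedback on such a mode is three fifths of the one in the DSS model.

Theorem \ref{thm:main} holds for all configurations satisfying \eqref{H1} and \eqref{H2}, including lattices. In contrast with \cite{HMS,GVH}, the limit does not depend on the initial microstructure, which translational diffusion erases.

Two restrictions remain. First, the proof needs $\lambda\le N^{-\gamma}$ for some $\gamma>0$, so it covers neither a fixed volume fraction nor Einstein's correction to the viscosity. Second, the noises and the contact forces act directly on the swimmers, with fixed diffusivities as in \cite{SS}. Thermal noise transmitted by the fluid, lubrication between touching bodies, and the case $D_0=0$ are not treated.

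\appendix

\section{Proof of Lemma \ref{lem:W}}\label{app:W}

We take $a=1$ and write $S^p,\mR^p$ for the operators of the body $K^p$. Fix $m\ge2$, and work in the space of divergence-free $C^m$ fields on the closed unit ball, modulo constants. Let $T(y,q)w:=(S^qw)(y+\cdot)$. We have $S^{Oe_3}=O_*S^{e_3}O_*^{-1}$ and $\mR^{Oe_3}=O\mR^{e_3}O_*^{-1}$. By Lemma \ref{lem:refl}(ii), it follows that $T(y,q)$ and $\mR^p$ are of class $C^{m-2}$ in $q$ and $p$ for the operator norm, and that $T$ and these derivatives are $O(|y|^{-3})$.

The fields seen by the two swimmers solve
\[
w_1=v[q](y+\cdot)+T(y,q)w_2,\qquad w_2=v[p](-y+\cdot)+T(-y,p)w_1.
\]
Solving this linear system with arbitrary sources amounts to applying $S_{\{1,2\}}$ to them. By Lemma \ref{lem:refl}, it is thus invertible, uniformly for $|y|\ge R$. Hence $w_1,w_2$ and their derivatives in $(p,q)$ up to order $m-2$ are $O(|y|^{-3})$. We set
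\[
W^\flat:=\mR^p\big(v[q](y+\cdot)\big),\qquad W^\sharp:=\mR^pT(y,q)w_2.
\]
The bounds on $W^\sharp$ follow since $m$ is arbitrary, and the expansion of $W^\flat$ follows from \eqref{faxen}. Stokes flows are biharmonic, so $W^\flat$ is biharmonic in $|y|>2$. Its spherical mean is then a combination of $r^2,r,1,r^{-1}$. Being $O(r^{-3})$, it vanishes. \qed

\section{Proof of Proposition \ref{prop:pde}}\label{app:pde}

Write $u[f']-u[f]=\tilde u[h]$ and $\omega[f']-\omega[f]=\tilde\omega[h]$, which are linear in $h$. The Sobolev and Calder\'on--Zygmund inequalities give
\begin{equation}\label{CZ}
\|\tilde u[h]\|_{L^6}\lesssim\|h\|,\qquad\|\tilde\omega[h]\|_{L^q_xC^4_p}\lesssim\|h\|_{L^q_xH^{-4}_p}\quad(1<q<\infty).
\end{equation}

\noindent$\bullet$ \emph{Existence.} Replace $u[f],\omega[f]$ by $u[\eta_\kappa\star f],\omega[\eta_\kappa\star f]$. This is a McKean--Vlasov equation with smooth bounded kernels, so it has a global solution with values in probability densities \cite{Szn}, which is regular by linear parabolic theory. The bounds below are uniform in $\kappa$. The density $\rho=\int f\dd p$ solves
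\[
\partial_t\rho+u\cdot\na\rho-D_0\Delta\rho=-U_0\dv\int pf\dd p,\qquad\Big|\int pf\dd p\Big|\le\rho.
\]
Since $\dv u=0$, we get $\frac{\mathrm d}{\mathrm dt}\|\rho\|_{L^q}^q\lesssim\|\rho\|_{L^q}^q$ for $2\le q<\infty$. So $u$ is bounded, the first moment is bounded, and $\omega$ is bounded in $L^q_xC^4_p$. In
\[
\partial_tf-D_0\Delta_xf+(U_0p+u)\cdot\na_xf=D_r\Delta_pf-\dv_p(\omega f),
\]
the right side has $H^{-4}_p$ norm $O((1+\sup_p|\omega|)\rho)$, which is bounded in $L^2\cap L^4$. Moreover $\|\na\Gamma_t\|_{L^1}\lesssim t^{-1/2}$ and $\|\na\Gamma_t\|_{L^{4/3}}\lesssim t^{-7/8}$. Duhamel's formula in $x$ and Gronwall's lemma therefore bound $f$ in $(H^1\cap W^{1,\infty})(\R^3;H^{-4})$.

Then $\partial_tf$ is bounded in $H^{-1}(\R^3;H^{-4})$, so $f$ is bounded in $C^{1/2}([0,T];\mathcal H)$. It is also bounded in $L^2(\R^3;H^{-2})$, with uniformly small tails. By the Arzel\`a--Ascoli theorem, a subsequence converges in $C([0,T];\mathcal H)$. By \eqref{CZ}, the limit solves \eqref{limit}.

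\smallskip\noindent$\bullet$ \emph{Stability.} With $\varphi=(1-\Delta_p)^{-4}h$, the left side of \eqref{stab} equals
\[
\int h\,u[f']\cdot\na_x\varphi+\int\big(U_0ph+f\tilde u[h]\big)\cdot\na_x\varphi+\int f\,\tilde\omega[h]\cdot\na_p\varphi+\int h\,\omega[f']\cdot\na_p\varphi.
\]
The first term is $\frac12\int u[f']\cdot\na|h|^2=0$. The second is $\lesssim(1+\|\rho\|_{L^3})\|h\|\|\na_xh\|$, and the third is $\lesssim\|\rho\|_{L^\infty}\|h\|^2$. For the fourth, we commute $(1-\Delta_p)^2$ with $\omega\cdot\na_p$ and integrate the top-order term by parts. This gives
\[
\Big|\int_{\mS^2}(1-\Delta_p)^2\varphi\;(1-\Delta_p)^2(\omega\cdot\na_p\varphi)\Big|\lesssim\|\omega\|_{C^4}\|\varphi\|_{H^4}^2.
\]
By \eqref{CZ} and the Gagliardo--Nirenberg inequality, the fourth term is thus
\[
\lesssim(1+\|h\|)\|h\|^2_{L^4_xH^{-4}_p}\lesssim(1+\|h\|)\|h\|^{1/2}\|\na_xh\|^{3/2}.
\]
Young's inequality gives \eqref{stab}. Uniqueness follows from \eqref{stab} and Gronwall's lemma. \qed

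\end{document}
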